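\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{que}[thm]{Question}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\lVert#1\rVert}

\title[A subexponential Margulis lemma]{A subexponential Margulis lemma in variable negative curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that, for large $n$, the number $\exp(-n^{1/3}\log^{40}n)$ is a Margulis number for every closed $n$-manifold with sectional curvature $-1\le K<0$. The classical bounds decay exponentially in $n$.
\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a complete simply connected Riemannian $n$-manifold with sectional curvature $-1\le K\le 0$, and let $\Gamma$ be a discrete torsion-free group of isometries of $X$. For $x\in X$ and $r>0$ we write
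$$B_x(r):=\{\gamma\in\Gamma : d(x,\gamma x)\le r\},\qquad N_x(r):=\#B_x(r).$$
The Margulis lemma says that $B_x(\eps)$ generates a virtually nilpotent group once $\eps$ is below a constant depending only on $n$ \cite{BGS}. If $M=\Gamma\backslash X$ is closed and negatively curved, this group is cyclic. A number $\eps$ for which it is cyclic at every $x$ is called a \emph{Margulis number} for $M$. Margulis numbers set the scale of the thick--thin decomposition, and so they enter the volume and finiteness theorems for negatively curved manifolds \cite{Gro}.

\subsection{The Dependence on the Dimension}

The classical proofs use the pigeonhole principle to find elements whose rotational part is close to the identity. This requires words whose length is at least exponential in $n$, and the resulting constants are exponentially small. For variable curvature the standard explicit treatment is that of Buser and Karcher \cite[\S2.5]{BK}, with constants of order $4^{-n}$. Kellerhals \cite{Kel} gave a better bound in constant curvature, which is also exponentially small.

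In the other direction, an example of Kapovich shows that the Margulis constant of hyperbolic $n$-space is at most $C/\sqrt n$. Belolipetsky \cite{Bel} presents this example, poses the problem of improving the lower bound, and suggests that a polynomial bound should hold. The first thing to decide is whether the exponential loss is real. We consider this in variable curvature, where the group need not come with a linear representation.

\begin{que}\label{q}
Are there closed $n$-manifolds with $-1\le K<0$ whose Margulis numbers are all exponentially small in $n$?
\end{que}

We show that the answer is no. Strict negativity of the curvature is used only through the following algebraic property, named in \cite{MR}.

\begin{dfn}
A group $\Gamma$ is \emph{CSA} if every maximal abelian subgroup $H$ is malnormal, that is, $H\cap wHw^{-1}=\{1\}$ for all $w\notin H$.
\end{dfn}

In a CSA group the centralizer of a nontrivial element is the unique maximal abelian subgroup containing it. Here is our main result.

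\begin{thm}\label{main}
There is an absolute constant $n_0$ with the following property. Let $n\ge n_0$, let $X$ be a complete simply connected $n$-manifold with $-1\le K\le 0$, and let $\Gamma$ be a discrete torsion-free CSA group of isometries of $X$. Put
$$\eps_n:=\exp\left(-n^{1/3}\log^{40}n\right).$$
Then $B_x(\eps_n)$ generates an abelian group for every $x\in X$.
\end{thm}

Suppose that $K<0$ and that $\Gamma$ has no parabolic elements. Each nontrivial element then has a unique axis, and the stabilizer of that axis is infinite cyclic. These stabilizers are the maximal abelian subgroups, and they are malnormal. This gives the following.

\begin{cor}\label{closed}
For $n\ge n_0$, the number $\eps_n$ is a Margulis number for every closed $n$-manifold with $-1\le K<0$.
\end{cor}

Torsion-free hyperbolic groups are CSA, so the theorem also covers closed manifolds with $-1\le K\le0$ and hyperbolic fundamental group. It covers pinched negatively curved manifolds of any volume whose parabolic subgroups are abelian as well. We do not reach a polynomial bound, and we do not treat torsion or nonabelian parabolic subgroups.

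The proof replaces the pigeonhole principle in $O(n)$ by a descent on dimension. Suppose that at some scale the orbit stays close to a $k$-dimensional subspace. We count the conjugates of a maximal abelian subgroup, as one does for a Frobenius complement in a finite group. An element with rotational part $O$ contributes about $1/\det(I-O)$ to this count, and these contributions are large on average. Hence at a somewhat smaller scale the growth exponent of a suitable orbit is well below $k$. This produces a subspace of smaller dimension, and repeating the step gives a contradiction.

Several ingredients are borrowed. Gaussian sums over orbits are used as Banaszczyk \cite{Ban} uses them for lattices. Lemma \ref{zass} is a version of Zassenhaus' commutator argument. Lemma \ref{entropy} rests on the entropy method for harmonic functions of \cite{EK,BDKY}. Lemma \ref{gain} uses the bound of Welch \cite{Wel}, and the idea of making $\det(I-O)$ small by a positivity argument goes back to Blanksby and Montgomery \cite{BM}.

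Section 2 collects background, and Section 3 contains two lemmas on orthogonal matrices. Section 4 describes the group near a critical point of a Gaussian sum. Section 5 finds the first subspace, and Section 6 carries out the descent.

\section{Background Material}

Throughout, $n$ is large, $c$ and $C$ are positive absolute constants, and $O^*(f)$ denotes a quantity bounded by $n^Cf$. We set
$$\lambda:=\log^2n,\qquad Q:=e^{\lambda},\qquad \tau:=e^{-\lambda^5},\qquad L:=n^{1/3}\lambda^{20},\qquad \eps:=e^{-L}=\eps_n .$$
Thus $O^*(1)\le Q^{o(1)}$. The operator norm is $\norm{\cdot}$, the Hilbert--Schmidt norm is $\norm{\cdot}_2$, and $P_U$, $P_U^\perp$ are the orthogonal projections onto $U$, $U^\perp$.

We prove Theorem \ref{main} by contradiction. After rescaling the metric, we assume from now on that
\begin{equation}\label{standing}
-\eps^2\le K\le 0,\qquad\text{and $B_o(1)$ generates a nonabelian group for some $o\in X$.}
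\end{equation}
All radii and scales that we choose will lie in $[e^{-L/10},e^{L/10}]$.

\subsection{Comparison Geometry}

The following estimates are standard, and their constants do not depend on $n$; see \cite[\S6]{BK}.

\begin{lem}\label{comp}
Let $v,w\in T_xX$ have length at most $R\le1/\eps$, let $y=\exp_xv$, and let $w'\in T_yX$ be the parallel transport of $w$. Then
\begin{gather*}
|v-w|\le d(\exp_xv,\exp_xw)\le(1+C\eps^2R^2)|v-w|,\\
d(\exp_x(v+w),\exp_yw')\le C\eps^2R\,|v||w| .
\end{gather*}
Parallel transport around the geodesic triangle $x,y,\exp_yw'$ is within $C\eps^2|v||w|$ of the identity. If $d$ is the distance to a point, then $I\preceq\operatorname{Hess}(d^2/2)\preceq(1+\eps^2d^2)I$ on all of $X$.
\end{lem}

For $\gamma\in\Gamma$ put $b_x(\gamma):=\exp_x^{-1}(\gamma x)$. Let $A_x(\gamma)\in O(T_xX)$ be $d\gamma$ followed by parallel transport from $\gamma x$ to $x$. When the base point is clear we drop it, and write $|\gamma|=|b(\gamma)|$. Lemma \ref{comp} gives
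\begin{equation}\label{mult}
\begin{aligned}
A(\gamma\delta)&=A(\gamma)A(\delta)+O(\eps^2|\gamma||\delta|),\\
b(\gamma\delta)&=b(\gamma)+A(\gamma)b(\delta)+O\big(\eps^2|\gamma||\delta|(|\gamma|+|\delta|)\big).
\end{aligned}
\end{equation}
At our scales, and up to errors $O(e^{-L})$, distances in normal coordinates at $x$ are Euclidean and $\gamma$ acts by $v\mapsto A(\gamma)v+b(\gamma)$. Up to the same error, if $y=\exp_xv$ and the tangent spaces are identified by parallel transport, then
\begin{equation}\label{move}
A_y(\gamma)=A_x(\gamma),\qquad b_y(\gamma)=b_x(\gamma)+(A_x(\gamma)-I)v .
\end{equation}

\begin{lem}\label{count}
Let $\rho\le r$.
\begin{enumerate}
\item $N_x(r)\le(3r/\rho)^ne^{2n\eps r}N_x(\rho)$. Here $r$ may be arbitrarily large.
\item If $\Omega\subseteq B_x(r)$ and $b_x(\Omega)$ lies within $\rho/10$ of a $k$-dimensional subspace, then $\#\Omega\le(Cr/\rho)^kN_x(\rho)$.
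\end{enumerate}
\end{lem}

\begin{proof}
A ball of radius $\rho$ centered at an orbit point contains $N_x(\rho)$ orbit points. It therefore suffices to bound the size of a maximal $\rho$-separated set of the orbit points in question. For (1) compare volumes in $X$. For (2) project to the subspace and compare volumes there.
\end{proof}

\subsection{Gaussian Sums}

Define
$$Z(x,y;s):=\sum_{\gamma\in\Gamma}e^{-d(y,\gamma x)^2/2s^2},\qquad Z_x(s):=Z(x,x;s).$$
The function $Z(x,y;s)$ is symmetric in $x,y$ and $\Gamma$-invariant in each. Its terms, normalized, form a probability measure on $\Gamma$, which for $y=x$ we call $\nu_{x,s}$.

By Lemma \ref{count}(1), if $d(y,\Gamma x)=O^*(s)$, then this measure is concentrated on the elements with $d(y,\gamma x)=O^*(s)$. The remaining elements contribute at most $e^{-n}$ to the mass and to the first four moments of $d(y,\gamma x)/s$. For $\nu_{x,s}$ the cutoff can be taken to be $ns$. We also have
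\begin{equation}\label{ZN}
e^{-1/2}N_x(s)\le Z_x(s)\le2N_x(ns),\qquad Z(x,y;s)\le Z_x(2s).
\end{equation}
For the last inequality, note that the orbit point $p$ nearest to $y$ satisfies $d(p,\gamma x)\le2d(y,\gamma x)$ for all $\gamma$.

\begin{lem}\label{gibbs}
Suppose $d(y,\Gamma x)=O^*(s)$. Let $m$ be the mean and $s^2D$ the covariance of $\exp_y^{-1}(\gamma x)$ under the measure above. Then $\nabla_y\log Z(x,y;s)=m/s^2$, $|m|=O^*(s)$ and $\norm D=O^*(1)$. For $\delta\in B_y(s)$, with $A=A_y(\delta)$ and $b=b_y(\delta)$, we have
$$(A-I)m=(D-I)b+O^*\big(|b|^2/s+e^{-L}|b|\big),\qquad\norm{AD-DA}=O^*(|b|/s).$$
\end{lem}

\begin{proof}
The vector field $v=\exp_y^{-1}(\gamma x)$ is the gradient of $-d(y,\gamma x)^2/2$. This and the moment bounds give the first assertions. By Lemma \ref{comp} we have $\nabla v=-I+O(\eps^2|v|^2)$. Differentiating in $y$ under the sum gives
$$\nabla m=D-I+O^*(\eps^2s^2),\qquad\nabla D=O^*(1/s).$$
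The fields $m$ and $D$ are $\Gamma$-equivariant. So their values at $\delta y$, transported to $y$, are $Am$ and $ADA^{-1}$. Integrate along the geodesic from $y$ to $\delta y$.
\end{proof}

For $z\in X$ and $R\ge Qs$ we will maximize the $\Gamma$-invariant function
\begin{equation}\label{F}
F_s(y):=\log Z_y(s)+\log Z(z,y;R).
\end{equation}
The second term keeps the maximizer near the orbit of $z$. Indeed, if $d=d(y,\Gamma z)$, then \eqref{ZN} gives $Z(z,y;R)\le e^{-d^2/4R^2}Z_z(3R)$ and $Z_y(s)\le2N_z(2d+ns)$. By Lemma \ref{count}(1),
$$F_s(y)-F_s(z)\le-d^2/4R^2+O^*(1+d/R).$$
So the maximum is attained, and it is attained at a point $x$ with $d(x,z)=O^*(R)$. We always choose maximizers in this way.

\begin{dfn}
The pair $(x,s)$ is \emph{critical} if $x$ is such a maximizer of $F_s$, for some $z$ and some $R\ge Qs$.
\end{dfn}

At a critical pair, let $m,D$ be the quantities of Lemma \ref{gibbs} for $Z(x,\cdot\,;s)$, and let $m',D'$ be those for $Z(z,\cdot\,;R)$, all evaluated at $x$. Since $Z$ is symmetric and $\nabla F_s(x)=0$,
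\begin{equation}\label{crit}
m=-\frac{s^2}{2R^2}\,m' .
\end{equation}
Also, $F_s(x)\ge F_s(z)$ and \eqref{ZN} give
\begin{equation}\label{value}
\log Z_x(s)\ge\log Z_z(s)-\log\frac{Z_z(2R)}{Z_z(R)} .
\end{equation}

\section{Almost Commuting Rotations}

In this section $1\le k\le n$, and $O_1,\dots,O_N$ are orthogonal $k\times k$ matrices with $\norm{O_iO_j-O_jO_i}\le1/Q$ for all $i,j$.

\begin{lem}\label{rank}
The matrices $O_i$ lie within Hilbert--Schmidt distance $o(1)$ of a real subspace $\mathcal E$ of $\mathbb C^{k\times k}$ of dimension at most $2k$.
\end{lem}

\begin{proof}
Consider the Hermitian matrices $(O_i+O_i^T)/2$ and $(O_i-O_i^T)/(2\sqrt{-1})$. It is enough to show that they lie within $o(1)$ of a real subspace of dimension $k$, and we may assume that they span more than $k$ dimensions. Choose $k$ of them spanning the largest $k$-dimensional volume. Add the one farthest from their span, and call its distance $\eta$.

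By maximality, each of these $k+1$ matrices is at distance at least $\eta$ from the span of the others. So an orthonormal basis $T_0,\dots,T_k$ of their span is obtained from them with coefficients at most $1/\eta$. Hence $\norm{[T_i,T_j]}_2=O^*(1/Q\eta^2)$.

Let $T=\sum_iT_i\otimes T_i$, and let $S$ be the flip on $\mathbb C^k\otimes\mathbb C^k$. Since $T^2\succeq0$ and $\tr\sum_iT_i^2=k+1$, we have
\begin{align*}
k+1=\tr T^2\ge\tr(T^2S)&=\tr\Big[\Big(\sum_iT_i^2\Big)^2\Big]-\frac12\sum_{i,j}\norm{[T_i,T_j]}_2^2\\
&\ge\frac{(k+1)^2}{k}-\frac12\sum_{i,j}\norm{[T_i,T_j]}_2^2 .
\end{align*}
The last sum is therefore at least $2$, which gives $\eta=O^*(Q^{-1/2})$.
\end{proof}

From now on $\theta:=1-1/n$.

\begin{lem}\label{gain}
Let $\ell$ be an integer with $1\le\ell\le Ck/\lambda^2$ and $\log N\ge\lambda\ell$. Then for some $j$,
$$\sum_{i\ne j}\frac1{\det(I-\theta O_iO_j^{-1})}\ge Ne^{c\sqrt{k\ell}} .$$
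\end{lem}

\begin{proof}
All the determinants are positive. We have $\norm{(O_iO_j^{-1})^p-O_i^pO_j^{-p}}\le p^2/Q$, so the power series of the logarithm gives
$$-\log\det(I-\theta O_iO_j^{-1})=G_{ij}+o(1),\qquad G_{ij}:=\sum_{p\ge1}\frac{\theta^p}{p}\tr(O_i^pO_j^{-p}).$$
Each term of $G$ is a Gram matrix, and $G_{ij}\le k\log n$. Let $Y$ be $\theta$ times the Gram matrix of the orthogonal projections of the $O_i$ onto $\mathcal E$. Then $Y$ and $G-Y$ are positive semidefinite, $Y$ has rank at most $2k$, and $Y_{ii}\ge k/2$, $|Y_{ij}|\le k$.

We regard $Y$ and $G$ as functions of a uniformly random pair $(i,j)$. By the Schur product theorem, for every integer $p\ge0$,
\begin{equation}\label{schur}
M_p:=\E Y^p\ge0,\qquad\E\,Y^p(G-Y)\ge0 .
\end{equation}
The matrix $(Y_{ij}^\ell)$ has trace at least $N(k/2)^\ell$ and rank at most $\binom{2k+\ell-1}{\ell}\le(3ek/\ell)^\ell$. Cauchy--Schwarz applied to its eigenvalues gives Welch's bound $M_{2\ell}\ge(k\ell/33)^\ell$.

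Put $q^2:=M_{2\ell+2}/M_{2\ell}$. Then $k^2\ge q^2\ge M_{2\ell}^{1/\ell}\ge k\ell/33$. The weight $w:=Y^{2\ell}(Y+q)^2$ is nonnegative, and it has nonnegative coefficients as a polynomial in $Y$. By \eqref{schur},
$$\E\,wG\ge\E\,wY\ge2qM_{2\ell+2},\qquad M_{2\ell+2}\le\E w\le4M_{2\ell+2}.$$
So $G$ has mean at least $q/2$ under the density $w/\E w$. Under this density the event $G\ge q/4$ has probability at least $q/(4k\log n)$. The density is at most $n^{C\ell}$, so the event holds for a fraction at least $n^{-C\ell}$ of all pairs.

The diagonal pairs form a fraction $1/N\le e^{-\lambda\ell}$ and can be discarded. Thus for some $j$ the sum in the statement is at least $Nn^{-C\ell}e^{q/4}$. Finally, $\ell\log n=o(\sqrt{k\ell})$.
\end{proof}

\section{The Group Near a Critical Point}

In this section $(x,s)$ is a critical pair, $A$ and $b$ are taken at $x$, and $\E$ refers to $\nu_{x,s}$.

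\begin{lem}\label{flat}
There is a subspace $V=V(x,s)\subseteq T_xX$ such that $\langle Dv,v\rangle\ge(1-2n^{-2})|v|^2$ for $v\in V$, and such that for every $\gamma\in B_x(s)$,
$$|P_V^\perp b(\gamma)|=O^*\big(|\gamma|/s+e^{-L}\big)|\gamma|,\qquad\norm{[A(\gamma),P_V]}=O^*(|\gamma|/s).$$
In particular,
\begin{equation}\label{slope}
\dim V\le\frac{\partial\log Z_x(s)}{\partial\log s}+\frac2n .
\end{equation}
\end{lem}

\begin{proof}
Consider the symmetric operator $J:=D-I+\frac{s^2}{2R^2}(D'-I)$. Apply $A(\gamma)-I$ to \eqref{crit} and use Lemma \ref{gibbs} on both sides. This gives
$$Jb(\gamma)=O^*\big(|\gamma|/s+e^{-L}\big)|\gamma|,\qquad\norm{[A(\gamma),J]}=O^*(|\gamma|/s).$$
Some interval of length $n^{-4}$ inside $(0,n^{-2})$ contains no eigenvalue of $|J|$. Let $V$ be the span of the eigenvectors of $|J|$ with eigenvalues below this interval.

On $V^\perp$ the operator $J$ has an inverse of norm at most $n^4$, which gives the bound on $P_V^\perp b$. In an eigenbasis of $J$, the entries of $A$ between $V$ and $V^\perp$ are at most $n^4$ times those of $[A,J]$. This gives the bound on $[A,P_V]$. The bound on $D$ holds because $D-I=J+O^*(Q^{-2})$. Finally, \eqref{slope} follows from $\tr D\le\E|b|^2/s^2=\partial\log Z_x(s)/\partial\log s$.
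\end{proof}

\begin{dfn}
Let $U\subseteq T_zX$ be a subspace. The triple $(z,r,U)$ is \emph{flat} if $|P_U^\perp b_z(\gamma)|\le\tau r$ and $\norm{[A_z(\gamma),P_U]}\le\tau$ for all $\gamma\in B_z(r)$.
\end{dfn}

By Lemma \ref{flat}, the triple $(x,\tau s/Q,V)$ is flat. The next lemma shows when a ball of this small radius still has many elements.

\begin{lem}\label{small}
Suppose $\E|P_W^\perp b|^2\le s^2/Q^3$ for a subspace $W$ of dimension $k$. Then $\dim V\le k$, and
$$\log N_x(\rho)\ge\log Z_x(s)-C(k+1)\log(s/\rho)\qquad\text{for }\rho\le s/Q .$$
\end{lem}

\begin{proof}
The quadratic form $D$ is at least $1/2$ on unit vectors of $V$, and it is $o(1)$ on those of $W^\perp$. So $V\cap W^\perp=0$.

The elements with $|b|\le ns$ and $|P_W^\perp b|\le s/10Q$ carry at least half of $\nu_{x,s}$, so there are at least $Z_x(s)/2$ of them. Lemma \ref{count}(2) now proves the claim for $\rho=s/Q$. For smaller radii, Lemmas \ref{flat} and \ref{count}(2) give $N_x(\rho)\le C^{\dim V}N_x(\rho/2)$, and we iterate.
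\end{proof}

\begin{lem}\label{zass}
Suppose $B_x(s/Q)$ is not contained in an abelian subgroup. Then every abelian subgroup $H$ satisfies $\#\big(H\cap B_x(s/Q^2)\big)\le C^{\dim V}$.
\end{lem}

\begin{proof}
Put $r:=s/\sqrt Q$. For $|\gamma|\le10r$ define an operator on $V\oplus\R$ by
$$E(\gamma):=\begin{pmatrix}P_VA(\gamma)|_V&P_Vb(\gamma)/r\\0&1\end{pmatrix},\qquad\text{and put }\ \langle\gamma\rangle:=\norm{E(\gamma)-I}.$$
By Lemma \ref{flat} we have $|\gamma|\le2r\langle\gamma\rangle$. Since $\Gamma$ acts freely, $\langle\gamma\rangle>0$ for $\gamma\ne1$. The off-diagonal blocks of $A(\gamma)$ with respect to $V$ have norm $o(|\gamma|/r)$. So \eqref{mult} gives
\begin{equation}\label{E}
E(\gamma\delta)=E(\gamma)E(\delta)+o\big(|\gamma||\delta|/r^2\big).
\end{equation}

Fix a small constant $c_0$, and let $\mathcal N$ be the finite set of nontrivial $\gamma\in B_x(r)$ with $\langle\gamma\rangle\le2c_0$. For $\gamma,\delta\in\mathcal N$, apply \eqref{E} to both sides of $[\gamma,\delta]\cdot\delta\gamma=\gamma\delta$. We obtain $\langle[\gamma,\delta]\rangle\le C\langle\gamma\rangle\langle\delta\rangle$. If $c_0$ is small, an element of $\mathcal N$ minimizing $\langle\cdot\rangle$ must therefore commute with all of $\mathcal N$. Hence $\mathcal N$ lies in one maximal abelian subgroup $H_0$.

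Suppose a nontrivial $\gamma\in B_x(s/Q)$ has $\langle\gamma\rangle\le c_0$. For $w\in B_x(s/Q)$ the operator $E(w)$ is within $o(1)$ of an isometry, so $w\gamma w^{-1}\in\mathcal N$. Malnormality gives $w\in H_0$ for all such $w$, contrary to the hypothesis. Thus $\langle\gamma\rangle>c_0$ for all nontrivial $\gamma\in B_x(s/Q)$.

For $h\in H\cap B_x(s/Q^2)$, replace $P_VA(h)|_V$ by a nearest orthogonal operator on $V$. These operators commute up to $1/Q$. By the last paragraph they are $c_0/2$-separated in operator norm. By Lemma \ref{rank} they lie within $o(1)$ of a space of dimension at most $2\dim V$. Comparing volumes of operator norm balls in that space finishes the proof.
\end{proof}

\section{The First Subspace}

To start the descent we need a flat triple whose dimension is much smaller than the logarithm of the size of its ball. We first show that slow growth above the scale $s$ gives the hypothesis of Lemma \ref{small}.

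\begin{lem}\label{entropy}
Let $\Delta\ge1$. Suppose that $\log Z_x(s/\tau)\le\log Z_x(s)+\Delta$, and that the mean of $b_x$ under $\nu_{x,s}$ has length at most $se^{-n^{1/3}}$. Then there is a subspace $W$ with $\dim W\le C\lambda\Delta$ such that $\E|P_W^\perp b_x|^2\le s^2/Q^3$ under $\nu_{x,s}$.
\end{lem}

\begin{proof}
We measure $b$ in units of $s$. Let $\mu$ be $\nu_{x,s}$ conditioned on $B_x(ns)$, and let $\mu^N$ be its $N$th convolution power. We only use $N\le e^{C\lambda^4}$. The atoms of $\mu$ have mass at most $2/Z_x(s)$, and $\mu^N$ is supported in $B_x(s/\tau)$. So the Shannon entropies satisfy
\begin{equation}\label{ent}
\mathsf H(\mu)\le\mathsf H(\mu^N)\le\mathsf H(\mu)+\Delta+2 .
\end{equation}

Let $\gamma_1,\gamma_2,\dots$ be independent with law $\mu$. By \eqref{mult}, $b(\gamma_1\cdots\gamma_N)$ differs by at most $e^{-cn^{1/3}}$ from the martingale
$$\sum_{i\le N}A(\gamma_1)\cdots A(\gamma_{i-1})\big(b(\gamma_i)-\E_\mu b\big),$$
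whose increments are at most $2n$. Errors of this size are only multiplied by factors $e^{O(\lambda^4)}$ below, and we suppress them. Thus, under $\mu^N$, the vector $b$ has mean zero and $\E|b|^4=O^*(N^2)$.

Put $\Sigma_N:=N^{-1}\E_{\mu^N}bb^T$ and $T_N(S):=\E_{\mu^N}ASA^T$. Then $\tr\Sigma_N=O^*(1)$, and
\begin{equation}\label{avg}
\Sigma_{NM}=\frac1M\sum_{j<M}T_N^j(\Sigma_N).
\end{equation}
Take $\sigma:=Q^{-4}$, $M:=\lceil Q^{20}\rceil$ and $f(N):=\log\det(I+\Sigma_N/\sigma)$. We will prove that $f(1)\le C\lambda\Delta$. The lemma then follows with $W$ the span of the eigenvectors of $\Sigma_1$ with eigenvalue at least $\sigma$.

We may assume $f(1)\ge1$. By \eqref{avg} and concavity, $f(M^i)$ is nondecreasing in $i$. It is also at most $5n\lambda$. So there is $N=M^i$ with $i\le\lambda^3$ such that $f(NM)\le(1+\lambda^{-2})f(N)$. Write $\Sigma=\Sigma_N$ and $\Sigma'=\Sigma_{NM}$. Concavity of $\log\det$, together with the inequality $\log(1+2u)\ge(1+c/\lambda)\log(1+u)$ for $0\le u\le Q^5$, gives
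\begin{align}
\tr\big(\Sigma(\Sigma'+\sigma I)^{-1}\big)&\ge\log\det\big(I+(\Sigma+\Sigma')/\sigma\big)-f(NM)\notag\\
&\ge\Big(1+\frac c\lambda\Big)\frac{f(N)+f(NM)}2-f(NM)\ge\frac{c}{2\lambda}f(1).\label{lower}
\end{align}

It remains to bound the trace by $C\Delta$. Let $\gamma\sim\mu^N$ and $\omega\sim\mu^{NM}$ be independent. Let $p_\gamma$ be the law of $\gamma\omega$ given $\gamma$, let $p$ be its unconditional law, and put $h(\gamma)^2:=\sum(\sqrt{p_\gamma}-\sqrt p)^2$. This quantity is at most the relative entropy of $p_\gamma$ with respect to $p$. The entropy increments of a random walk are nonincreasing \cite{KV}. Hence, by \eqref{ent},
$$\E h(\gamma)^2\le\mathsf H(\mu^{N(M+1)})-\mathsf H(\mu^{NM})\le(\Delta+2)/M .$$

By \eqref{avg}, $T_N(\Sigma')-\Sigma'=O^*(1/M)$. Therefore
$$\E\norm{A(\gamma)\Sigma'A(\gamma)^T-\Sigma'}_2^2=2\tr\big(\Sigma'(\Sigma'-T_N(\Sigma'))\big)=O^*(1/M).$$
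Call $\gamma$ typical if $\norm{A(\gamma)\Sigma'A(\gamma)^T-\Sigma'}\le\sigma$ and $|b(\gamma)|^2\le\sigma NM$. The other elements have probability $O^*(1/M\sigma^2)$. By the fourth moment bound they contribute $o(1)$ to the trace in \eqref{lower}.

Let $\gamma$ be typical. The means of $b$ under $p_\gamma$ and $p$ are $b(\gamma)$ and $0$. Both second moment matrices are at most $2NM(\Sigma'+\sigma I)$. By Cauchy--Schwarz, for every vector $\xi$,
$$\langle\xi,b(\gamma)\rangle^2\le8NM\,h(\gamma)^2\,\langle\xi,(\Sigma'+\sigma I)\xi\rangle .$$
Equivalently, $\langle b(\gamma),(\Sigma'+\sigma I)^{-1}b(\gamma)\rangle\le8NMh(\gamma)^2$. Taking expectations and dividing by $N$ bounds the trace by $C\Delta$.
\end{proof}

\begin{lem}\label{start}
There are $\Phi\ge n^{1/3}$ and a flat triple $(z_0,r_0,U_0)$ with $1\le r_0\le e^{L/20}$ such that
\begin{enumerate}
\item $\log N_{z_0}(r_0)\ge(1-o(1))\Phi$;
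\item $(\dim U_0+1)\,n^{1/3}\lambda^{10}=o(\Phi)$;
\item every abelian subgroup has at most $e^{3\Phi/4}$ elements in $B_{z_0}(10r_0)$.
\end{enumerate}
\end{lem}

\begin{proof}
Put $L_0:=n^{1/3}\lambda^{18}$ and $\phi_j:=\log N_o(e^{jL_0})$. The powers of a nontrivial element of $B_o(1)$ show that $\phi_1\ge L_0$. By Lemma \ref{count}(1), $\phi_j\le Cnj\phi_1$ for $j\le\lambda+1$. So $\phi_{j+1}\le\frac32\phi_j$ for some $1\le j\le\lambda$. Set $\Phi:=\phi_j$ and $\rho:=e^{jL_0}$.

Let $H$ be a maximal abelian subgroup. By \eqref{standing} there is $w\in B_o(1)\setminus H$. Malnormality makes the map $(h,h')\mapsto hwh'$ injective on $H\times H$. Hence
\begin{equation}\label{abel}
\#\big(H\cap B_o(\rho e^{L_0}/3)\big)\le N_o(\rho e^{L_0})^{1/2}\le e^{3\Phi/4}.
\end{equation}

By \eqref{ZN} and the pigeonhole principle, there is $R\in[\rho e^{L_0/2},\rho e^{3L_0/4}]$ with $\log(Z_o(2R)/Z_o(R))\le C\Phi/L_0$. Form $F_s$ with $z=o$ and this $R$. For $\rho\le s\le\rho e^{L_0/4}$, the number $\max F_s$ is nondecreasing in $s$ and lies in $[0,4\Phi]$. So there is $s$ in this range with
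$$\max F_{s/\tau}-\max F_s\le\Delta:=C\Phi\lambda^5/L_0 .$$

Let $x$ maximize $F_s$. Then $\log Z_x(s/\tau)\le\log Z_x(s)+\Delta$. By \eqref{value}, $\log Z_x(s)\ge(1-o(1))\Phi$. By \eqref{crit}, $|m|=O^*(s^2/R)\le se^{-n^{1/3}}$. So Lemma \ref{entropy} applies, and then so does Lemma \ref{small}.

Take $(z_0,r_0,U_0):=(x,\tau s/Q,V(x,s))$. We get $\dim U_0+1\le C\Phi\lambda^6/L_0$, which is (2). The loss in Lemma \ref{small} is at most $C\Phi\lambda^{11}/L_0$, which gives (1). Finally, (3) follows from \eqref{abel}, since $d(x,o)=O^*(R)$.
\end{proof}

\section{The Descent}

We keep $\Phi$ and $(z_0,r_0,U_0)$ from Lemma \ref{start}.

\begin{lem}\label{step}
Let $(z,r,U)$ be flat, with $k:=\dim U\le\dim U_0$. Suppose that $d(z,z_0)\le2r_0$, that $e^{-L/20}\le r\le r_0$, and that $\log N_z(r)\ge\frac45\Phi$. Then $k\ge cn^{1/3}$, and there is a flat triple $(z',r',U')$ with $d(z,z')\le r$ and $\tau^2r\le r'\le r/2$ such that
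$$\dim U'\le k-\frac{c\,n^{1/6}\sqrt k}{\lambda^5},\qquad\log N_{z'}(r')\ge\log N_z(r)-C(k+1)\lambda^5 .$$
\end{lem}

\begin{proof}
Put $R:=r/Q$ and $s_0:=R/Q$, and form $F_s$ with $z$ and $R$.

\medskip\noindent\emph{Step 1: maximizers inherit the subspace.}
Let $s_0e^{-2\lambda^4}\le s\le s_0$, and let $x=\exp_zv$ maximize $F_s$, so that $|v|=O^*(R)$. Transport $U$ to $x$ and put $v^\perp:=P_U^\perp v$. By \eqref{move}, every $\gamma\in B_x(ns)\subseteq B_z(r)$ satisfies
\begin{equation}\label{normal}
P_U^\perp b_x(\gamma)=(A(\gamma)-I)v^\perp+O(\tau r).
\end{equation}
The vector $m'$ is, up to a negligible tail, an average of the vectors $b_z(\gamma)-v$ with $\gamma\in B_z(r)$. So $P_U^\perp m'=-v^\perp+O(\tau r)$, and \eqref{crit} gives $\langle m,v^\perp\rangle\ge-C\tau r^2$. On the other hand, averaging \eqref{normal} over $\nu_{x,s}$ gives
$$\langle m,v^\perp\rangle=-\tfrac12\E|(A-I)v^\perp|^2+O(\tau r^2).$$
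It follows that
\begin{equation}\label{thin}
\E|P_U^\perp b_x|^2\le C\tau r^2\le\tau^{1/2}s^2 .
\end{equation}

By \eqref{value}, \eqref{ZN} and Lemma \ref{count}(2), we have $\log Z_x(s)\ge\log N_z(r)-C(k+1)\lambda^4$. Lemma \ref{small} now gives $\dim V(x,s)\le k$ and
\begin{equation}\label{many}
\log N_x(\rho)\ge\log N_z(r)-C(k+1)\big(\lambda^4+\log(s/\rho)\big)\qquad\text{for }\rho\le s/Q .
\end{equation}

\medskip\noindent\emph{Step 2: an abelian subgroup.}
In this step and the next, $s=s_0$. By \eqref{many} and Lemma \ref{start}(2), the ball $B_x(se^{-2\lambda^4-n^{1/3}})$ has more than $e^{3\Phi/4}$ elements. By Lemma \ref{start}(3) it is not contained in an abelian subgroup, so Lemma \ref{zass} applies at $(x,s)$.

Choose $g\ne1$ in this ball, let $H$ be its centralizer, and put
$$a_j:=\log\#\big(H\cap B_x(s/Q^{2j})\big),\qquad1\le j\le\lambda^3 .$$
The powers of $g$ give $a_j\ge n^{1/3}$, and Lemma \ref{zass} gives $a_j\le Ck$. In particular $k\ge cn^{1/3}$. Since $k\le n$, there is $j\le\lambda^3-1$ with $a_j\le(1+\lambda^{-2})a_{j+1}$. Set
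$$t:=s/Q^{2j+1},\qquad\Omega:=H\cap B_x(t/Q),\qquad\ell:=\lfloor a_{j+1}/\lambda^2\rfloor .$$
Then $\#(H\cap B_x(Qt))\le e^{2\ell}\,\#\Omega$ and $\ell=o(\sqrt{k\ell})$.

For $\gamma\in B_x(ns)$, let $O(\gamma)$ be an orthogonal operator on $U$ nearest to $P_UA(\gamma)|_U$. It is within $C\tau$ of $A(\gamma)|_U$, and $O$ is multiplicative up to $C\tau$. Apply Lemma \ref{gain} to the operators $O(h)$ with $h\in\Omega$. For a suitable $h_0\in\Omega$, the set $\Omega':=\Omega h_0^{-1}\setminus\{1\}\subseteq H\cap B_x(2t/Q)$ satisfies
\begin{equation}\label{dets}
\sum_{h\in\Omega'}\frac1{\det(I-\theta O(h))}\ge e^{c\sqrt{k\ell}}\ \#\big(H\cap B_x(Qt)\big).
\end{equation}

\medskip\noindent\emph{Step 3: counting conjugates.}
We bound the integral
$$\mathcal I:=\int_{\xi\in U,\ |\xi|\le2ns}e^{-|\xi|^2/2s^2}\,Z_{\exp_x\xi}(t)\,d\xi$$
from below. Call $u\in B_x(ns)$ good if $|P_U^\perp b(u)|\le\tau^{1/5}s$. By \eqref{thin}, the good elements carry at least half of $\nu_{x,s}$.

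Let $u$ be good, let $h\in\Omega'$, and let $\zeta\in U$ with $|\zeta|\le n^2t$. Put $\xi:=P_Ub(u)+O(u)\zeta$ and $y:=\exp_x\xi$. The point $u^{-1}y$ is within $C\tau^{1/5}s=o(t/Q)$ of $\exp_x\zeta$. Hence
$$d(y,uhu^{-1}y)\le|(I-O(h))\zeta|+3t/Q .$$
For orthogonal $O$ we have $|(I-\theta O)\zeta|^2=(1-\theta)^2|\zeta|^2+\theta|(I-O)\zeta|^2$. So the term of $uhu^{-1}$ contributes at least
$$c\,e^{-|b(u)|^2/2s^2}\exp\Big(-\frac{|(I-\theta O(h))\zeta|^2}{2\theta t^2}\Big)$$
to the integrand at $\xi$. The Gaussian in $\zeta$ has variance at most $n^2t^2$ in every direction, and $\theta^{k/2}\ge1/2$. Its integral over $|\zeta|\le n^2t$ is therefore at least $c\,(2\pi t^2)^{k/2}/\det(I-\theta O(h))$.

Next we bound how often one term is counted. Suppose that $(u,h)$ and $(u',h')$ both contribute at the same $\xi$, and that $uhu^{-1}=u'h'u'^{-1}$. Since $h\ne1$, malnormality gives $u^{-1}u'\in H$, and then $h=h'$. Moreover $d(ux,u'x)\le3n^2t\le Qt$. So each term is counted at most $\#(H\cap B_x(Qt))$ times. Summing over $u$ and $h$ and using \eqref{dets}, we obtain
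$$\mathcal I\ge c\,Z_x(s)\,(2\pi t^2)^{k/2}e^{c\sqrt{k\ell}} .$$

The weight $e^{-|\xi|^2/2s^2}$ has integral $(2\pi s^2)^{k/2}$ over $U$. So some $y$ with $d(x,y)\le2ns$ satisfies
$$\log Z_y(t)\ge\log Z_x(s)-k\log(s/t)+c\sqrt{k\ell}.$$
The second term of \eqref{F} has gradient $O^*(1/R)$ near $x$, so it changes by $o(1)$ between $x$ and $y$. We also have $\sqrt\ell\ge cn^{1/6}/\lambda$ and $\log(s/t)\le2\lambda^4$. Therefore
\begin{equation}\label{drop}
\max F_t\ge\max F_{s_0}-\kappa\log(s_0/t),\qquad\kappa:=k-\frac{c\,n^{1/6}\sqrt k}{\lambda^5}.
\end{equation}

\medskip\noindent\emph{Step 4: the new triple.}
Maximize $F_{s'}(z')-\kappa\log s'$ jointly over $z'\in X$ and $s'\in[t,s_0]$. By \eqref{drop} we can take $s'<s_0$. Then $(z',s')$ is critical, and $\partial\log Z_{z'}(s')/\partial\log s'\le\kappa$.

Put $r':=\tau s'/Q$ and $U':=V(z',s')$. The triple $(z',r',U')$ is flat, and \eqref{slope} gives $\dim U'\le\kappa+2/n$. This is the required bound, after decreasing $c$. The bound on $N_{z'}(r')$ is \eqref{many} for the pair $(z',s')$.
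\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Assume \eqref{standing}. Start from the triple of Lemma \ref{start}, and apply Lemma \ref{step} as long as its hypotheses hold. Each application lowers the square root of the dimension by at least $cn^{1/6}/\lambda^5$. Since $\dim U_0\le n$, the process must stop after at most $Cn^{1/3}\lambda^5$ steps.

During these steps the base point stays within $2r_0$ of $z_0$, because the radius is at least halved each time. The radius stays above $\exp(-Cn^{1/3}\lambda^{10})\ge e^{-L/20}$. The logarithm of the number of elements in the ball decreases in total by at most
$$C(\dim U_0+1)\,n^{1/3}\lambda^{10}=o(\Phi),$$
so it stays above $\frac45\Phi$. The last triple therefore still satisfies the hypotheses of Lemma \ref{step}. This is a contradiction.
\end{proof}

\end{document}
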